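\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\R}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\bH}{\mathbf H}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\Sel}{\tilde H^1_f}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
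\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Anticyclotomic $L$-functions and heights in Coleman families]{Anticyclotomic $p$-adic $L$-functions and the non-degeneracy of $p$-adic heights in Coleman families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every non-ordinary component of the eigencurve, outside a discrete set, we show that the definite anticyclotomic $p$-adic $L$-function vanishes to the order predicted by Bertolini and Darmon. We also show that generic anticyclotomic $p$-adic heights over imaginary multiquadratic fields have the largest rank allowed by complex conjugation; here the Selmer groups can have arbitrarily large dimension. No hypothesis is made on the residual representation or on any member of the family. The proof computes derivatives at non-classical points, where they become values on a second family of the opposite sign.
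\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and $N$ a positive integer prime to $p$. By a \emph{Coleman family} we mean a non-ordinary connected component $\X$ of the normalised cuspidal eigencurve, new of tame level $\Gamma_0(N)$, together with a square root of its weight character; the details are in \S\ref{families}. A point $x\in\X$ carries a self-dual two-dimensional Galois representation $V_x$, and we write $\Sel(F,V_x)$ for its extended Selmer group over a number field $F$. We call $x$ \emph{crystalline} if it comes from a refinement of slope less than $k-1$ of a newform $f_x\in S_k(\Gamma_0(N))$ and $V_x$ is the central Tate twist of the representation of $f_x$. In that case $\Sel(F,V_x)$ is the Bloch--Kato Selmer group. The forms $f_x$ have a common root number $w=w(\X)$.

We say that a property holds for \emph{almost all} $x$ if it fails at only finitely many points of each affinoid of $\X$. For any $h$, it then holds at all but finitely many crystalline points of slope at most $h$.

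Let $K$ be an imaginary quadratic field of discriminant prime to $Np$. Write $N=N^+N^-$, with the primes dividing $N^+$ split in $K$ and those dividing $N^-$ inert. In the definite setting, Gross points give a theta element $\Theta(x,s)$, where $s$ parametrises the characters of the anticyclotomic $\Z_p$-extension of $K$ near the trivial character $s=0$. The anticyclotomic $p$-adic $L$-function is
\[L_p(x/K,s)=\Theta(x,s)\,\Theta(x,-s).\]
For Hida families this function was introduced by Longo and Vigni \cite{LV}. Kim and Longo \cite{KL} proved a main conjecture for it, and deduced that its value at $s=0$ is non-zero provided that the Selmer group over $K$ is generically trivial.

If $w=-1$, the value at $s=0$ vanishes identically, and the problem is to find the order of the zero. For an elliptic curve, Bertolini and Darmon \cite{BD2} conjecture that it is $2\max(r^+,r^-)$, where $r^\pm$ are the dimensions of the eigenspaces of complex conjugation on the Selmer group. Our first result is the generic form of this conjecture in positive slope.

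\begin{theorem}\label{main1}
Let $\X$ be a Coleman family, and suppose that
\begin{itemize}
\item $N^-$ is square-free with an odd number of prime factors;
\item $p$ splits in $K$.
\end{itemize}
Then for almost all $x\in\X$,
\[\ord_{s=0}L_p(x/K,s)=\dim\Sel(K,V_x)=1-w.\]
\end{theorem}

On the algebraic side, the order of vanishing is governed by the anticyclotomic $p$-adic height pairing. Both eigenspaces of complex conjugation are isotropic for this pairing, so its rank is at most $2\min(r^+,r^-)$. Mazur and Bertolini--Darmon conjecture that equality holds \cite{BD1}; see also \cite{MR}. Our second result establishes this maximal non-degeneracy generically, for Selmer groups of arbitrarily large dimension.

Let $F$ be a compositum of quadratic fields, unramified at $p$. Let $\Sigma$ be the set of characters $\eta$ of $\Gal(F/\Q)$ for which the common root number $w(\X\otimes\eta)$ of the forms $f_x\otimes\eta$ is $-1$. Let $F_\Sigma\subseteq F$ be the sum of the corresponding eigenspaces, and let $r^+$ and $r^-$ be the numbers of even and odd characters in $\Sigma$. A continuous homomorphism $\rho:G_F\to\Q_p$ defines a height pairing $h_\rho$ on $\Sel(F,V_x)$. It also has a Sen weight $a_\rho\in F\otimes\Q_p$, defined by the equality $\rho=a_\rho\log\cyc$ in $\prod_{\mathfrak p\mid p}H^1(F_{\mathfrak p},\C_p)$. If $F$ is imaginary, $\rho$ is called \emph{anticyclotomic} when complex conjugation sends it to $-\rho$.

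\begin{theorem}\label{main2}
Let $\X$ be a Coleman family of any tame level, and let $F$ be as above.
\begin{enumerate}
\item Fix $\rho$. For almost all $x$, the group $\Sel(F,V_x)$ has dimension $r^++r^-$, and the rank of $h_\rho$ is at least the rank of the bilinear form $\Tr(a_\rho uv)$ on $F_\Sigma\otimes\Q_p$.
\item Suppose that $F$ is imaginary. For each $\rho$ in a non-empty Zariski open subset of the space of anticyclotomic homomorphisms, $h_\rho$ has rank exactly $2\min(r^+,r^-)$ for almost all $x$.
\end{enumerate}
\end{theorem}

In the situation of Theorem \ref{main1} with $w=-1$, the height on the two-dimensional space $\Sel(K,V_x)$ is thus generically non-degenerate for each $\Z_p$-extension of $K$ ramified at both primes above $p$, in particular for the anticyclotomic one. For $\eta$ of conductor prime to $N$ one has $w(\X\otimes\eta)=w\,\eta(-N)$. So if $N$ is not a square, $\min(r^+,r^-)$ is unbounded as $F$ varies.

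The earlier general non-degeneracy theorems known to us concern the cyclotomic height in rank one. They cover CM elliptic curves \cite{Ber}, families of CM abelian varieties \cite{BuD}, supersingular primes \cite{Kob} and certain Hida families \cite{Dis}. There are also results saying that one of the two refinements of a form has non-zero height \cite{BPS,AKS}. We stress that our method needs points of large slope. It says nothing about the derivative of $\Theta$, or about heights, along a Hida family.

The proofs have three ingredients.
\begin{itemize}
\item A supply of classical points with non-zero zeta element, and with non-zero central value when the sign allows it (\S\ref{zeta}). We view Kato's elements in completed homology, as Nakamura \cite{Nak2} and Colmez--Wang \cite{CW} do, and apply a multiplicity bound of Fu \cite{Fu}. We then induct on the level, changing the prime at each step as in the ``killing ramification'' method of Khare and Wintenberger. A local counterpart of our use of the two signs is in \cite{BKNO}, and central values in level one are studied $2$-adically in \cite{Xue}.
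\item The structure of the eigencurve near the boundary of weight space \cite{LWX,DY,HN}. It shows that infinitely many points of $\X$ come, by powers of $q\,d/dq$, from a single affinoid in a family $\X'$ of the opposite sign (\S\ref{companions}).
\item At those points, the first derivative on $\X$ is a value on $\X'$. The factorisation behind this is familiar from critical $p$-adic $L$-functions \cite{Bel}, and the change of parity at such points appears in \cite{PX}.
\end{itemize}

\section{Zeta elements and Iwasawa algebras of $\mathrm{PGL}_2$}\label{zeta}

This section provides the auxiliary non-vanishing statement, Proposition \ref{bounded}, and has its own notation. Here $\ell$ is any prime, possibly $2$, and we fix embeddings of $\bar\Q$ in $\C$ and $\bar\Q_\ell$. Newforms have even weight $k$ and trivial character. Implied constants are independent of $k$.

\subsection{Ranks and multiplicities}
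Put $G=\mathrm{PGL}_2(\Z_\ell)$ and $\Lambda=\Z_\ell[[G]][1/\ell]$, a noetherian ring. The group $H=\{g\in\mathrm{SL}_2(\Z_\ell):g\equiv1\bmod\ell^2\}$ is a uniform open subgroup of $G$, so $\Z_\ell[[H]]$ is a domain. For a finitely generated $\Lambda$-module $Q$, let $\rk Q$ be its rank over $\Z_\ell[[H]][1/\ell]$ divided by $[G:H]$. Put $\sigma_k=\Sym^{k-2}\Q_\ell^2\otimes\det^{1-k/2}$.

For odd $\ell$ the next lemma is in \cite{Fu}. We give a version of Fu's argument which includes $\ell=2$.

\begin{lemma}\label{fu}
The corank of a non-zero $\delta\in\Z_\ell[[H]]$ on $\Sym^n\Q_\ell^2$ is bounded independently of $n$.
\end{lemma}

\begin{proof}
View $\Sym^n$ as the homogeneous polynomials of degree $n$ in $X,Y$. Let $\U$ be the $\Z_\ell$-algebra generated by $e=X\partial_Y$, $f=Y\partial_X$, $x=X\partial_X$ and the central element $s=X\partial_X+Y\partial_Y$. It is free over $\Z_\ell[s]$ on the monomials $e^ax^b$ and $f^{a+1}x^b$ with $a,b\geq0$. Since $ef=x(s-x+1)$, the graded ring of $\U/(\ell,s-n)$ for the degree in $e,f,x$ is $\mathbb F_\ell[e,f,x]/(ef+x^2)$. Hence $\U/(\ell,s-n)$ is a domain.

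Let $\U_n$ be the image of $\U$ in $\End(\Sym^n)$. It has rank $(n+1)^2$, by absolute irreducibility. On $\Sym^n$ we have $e^a\prod_{i=0}^{n-a}(x-i)=0$ and $f^a\prod_{i=a}^{n}(x-i)=0$. So the $(n+1)^2$ monomials of degree at most $n$ span $\U_n$, and therefore form a basis.

The element $\delta$ acts on every $\Sym^n$ as $u=\int_H\exp(\log g)\,d\delta(g)$, where the exponential is computed in the $\ell$-adic completion of $\U$. We have $u\neq0$, because the matrix coefficients of the $\Sym^n$ span a dense space of functions on $H$. The coordinates of $u$ lie in $\Z_\ell\langle s\rangle$ and have finitely many common zeros in $\Z_\ell$, counted with multiplicity. Dividing by a polynomial in $s$ and discarding finitely many $n$, we may suppose that they have none. By compactness of $\Z_\ell$ there is then an integer $d$ with the following property: for every $n$, the specialisation of $u$ at $s=n$ is a power of $\ell$ times an element $u_n$ whose reduction modulo $\ell$ is non-zero of degree at most $d$.

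For $n\geq d$, the products $\beta u_n$, with $\beta$ a monomial of degree at most $n-d$, are linearly independent in $\U_n/\ell$. So $\End(\Sym^n)u_n$ has dimension at least $(n-d+1)^2$, and $u_n$ has rank at least $(n-d+1)^2/(n+1)\geq n+1-2d$.
\end{proof}

\begin{lemma}\label{rank}
Let $Q$ be a finitely generated $\Lambda$-module and $G'$ an open subgroup of $G$. Then
\[\dim(Q\otimes\sigma_k)_{G'}=[G:G']\,\rk(Q)\,k+O(1).\]
If $\ell=2$, then $12\rk Q$ is an integer.
\end{lemma}

\begin{proof}
The formula is clear for free modules, and follows from Lemma \ref{fu} for modules of rank zero. As $G$ has no non-trivial finite normal subgroup, $\Lambda$ is prime \cite[Theorem A]{AB}, so its ring of fractions is simple artinian. Thus for some $a\geq1$ and $b=a\rk Q$ there are maps $\Lambda^b\to Q^a$ and $Q^a\to\Lambda^b$ with cokernels of rank zero. These give the upper and the lower bound.

For $\ell=2$, let $G_1\subset G$ be the image of the matrices which, modulo $4$, are upper triangular of determinant $1$. It is a pro-$2$ group of index $12$. An element of order two in $G$ has trace zero, and if it is upper triangular modulo $4$ its determinant is $-1$ modulo $4$. So $G_1$ is torsion-free, and the local ring $\Z_2[[G_1]]$ has finite global dimension. Hence $Q$ has a finite free resolution over $\Z_2[[G_1]][1/2]$, whose Euler characteristic is $12\rk Q$.
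\end{proof}

\subsection{Zeta elements in completed homology}
For a newform $f$, let $V_f$ be the self-dual twist of its $\ell$-adic representation. Kato \cite[Theorem 12.5]{Kato} attaches an element $\mathbf z_\gamma$ of Iwasawa cohomology to each Betti class $\gamma$, linearly in $\gamma$. Take $\gamma$ with $\gamma^\pm\neq0$, and let $z(f)\in H^1(\Q_\ell,V_f)$ be the localisation of the central specialisation of $\mathbf z_\gamma$. It is well defined up to a non-zero scalar. Parts (1) and (3) of Kato's theorem give the following facts.
\begin{itemize}
\item[(K1)] $\exp^*z(f)\neq0$ if and only if $L(f,k/2)\neq0$.
\item[(K2)] If $\ell$ does not divide the level and $z(f)\neq0$, then $H^2(G_{\Q,S},V_f)=0$ for every finite set $S$ containing $\ell$ and the bad primes.
\end{itemize}
If $\ell$ does not divide the level, the kernel of $\exp^*$ is the line $H^1_f(\Q_\ell,V_f)$.

Fix $M$ prime to $\ell$ and $m\geq0$, and let $G_0(\ell^m)\subseteq G$ be the image of the matrices which are upper triangular modulo $\ell^m$. Let $Y_n$ be the modular curve for $\mathrm{PGL}_2$ of level $\Gamma_0(M)$ and full level $\ell^n$. Define $\bH$ to be the quotient of
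\[\Q\otimes\varprojlim_n H^1(Y_{n,\bar\Q},\Z_\ell(1))\]
by the images of the analogous modules for the proper divisors of $M$. It has commuting actions of $\Lambda$, of $G_\Q$, of the Hecke operators at primes not dividing $M\ell$, and of the Atkin--Lehner involution $W_M$.

By Poincar\'e duality, the cohomology of an open modular curve is given by modular symbols, that is, by coinvariants of $\mathrm{Div}^0(\mathbb P^1(\Q))$ tensored with the coefficients. This functor is right exact. It follows that $\bH$ is finitely generated over $\Lambda$, and that $(\bH\otimes\sigma_k)_{G_0(\ell^m)}$ is the $M$-new quotient of $H^1(Y_0(M\ell^m)_{\bar\Q},\sigma_k)(1)$. So, after extending scalars, each newform $f$ of level $M$ or $M\ell^m$ gives a projection $\pi_f:\bH\otimes\sigma_k\to V_f$. The space $(\bH\otimes\sigma_k)_G$ is the sum of the $V_f$ for $f$ of level $M$ and of an Eisenstein part of bounded dimension.

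Let $\mathcal D$ be the set of positive fundamental discriminants, including $1$, which are squares in $\Q_q$ for all $q\mid M\ell$. For $D\in\mathcal D$, the twist $f_D$ has the same root number as $f$, and the same representation of $G_{\Q_\ell}$.

\begin{lemma}\label{kato}
For each $D\in\mathcal D$ there is a class $\mathbf z_D\in H^1(\Q_\ell,\bH)$ with the following property. For every newform $f$ of level $M$ or $M\ell^m$ and weight $k\geq8$, the classes $\pi_f(g\mathbf z_D\otimes v)$, with $g\in G$ and $v\in\sigma_k$, span the same space as $z(f_D)$.
\end{lemma}

\begin{proof}
This is a reformulation of Kato's construction, and all references are to \cite{Kato}. Choose $c>1$ congruent to $1$ modulo $6MD\ell^{m+1}$. The Beilinson elements ${}_{c,c}z_{L,L}\in K_2(Y(L))$, for $L=MD\ell^n$, are norm compatible in $n$ (Proposition 2.3). Take their \'etale Chern classes and twist by the inverse of the compatible system of roots of unity given by the Weil pairing. Push forward to $Y_n\otimes\Q(\mu_D)$, project to the quadratic character of conductor $D$, and localise at $\ell$. This defines $\mathbf z_D$.

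It suffices to take for $g$ the image of some $\xi\in\mathrm{SL}_2(\Z)$ with $\xi\equiv1\bmod MD$, and for $v$ a monomial $X^{j-1}Y^{k-1-j}$ with $1\leq j\leq k-1$. By the definitions in \S\S8.4 and 8.9, $\pi_f(g\mathbf z_D\otimes v)$ is then the quadratic part of the zeta element of cyclotomic level $D$ with parameters $(k/2,j,\xi)$. Up to a non-zero constant, this is the central specialisation of $\mathbf z_\gamma$ for $f_D$, multiplied by
\[(c^2-c^{k/2+1-j})(c^2-c^{j+1-k/2})\prod_{q\mid M}\bigl(1-a_q(f)q^{-k/2}\bigr).\]
Here $\gamma$ corresponds to the modular symbol $\delta(f,j,\xi)$. For $D=1$ this is Lemma 13.10. Its proof compares dual exponentials at $s=k-1$ in the Iwasawa cohomology, which is free of rank one (Theorem 12.4). The formulas used, Theorems 6.6 and 9.7, hold at every cyclotomic level, so the same comparison applies to each $D$.

Finally take $\xi=1$ and $j\in\{k-2,k-1\}$. The displayed factor is then non-zero. The two symbols have opposite signs, and they are non-zero because $L(f,j)\neq0$. So one of them gives a non-zero multiple of $z(f_D)$.
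\end{proof}

\subsection{Induction on the level}

\begin{proposition}\label{bounded}
Fix $M$ and a prime $\ell\nmid M$. All but $O(1)$ newforms $f$ of level $M$ and weight $k$ satisfy the following conditions:
\begin{enumerate}
\item $L(f,k/2)\neq0$ if the root number of $f$ is $+1$;
\item $z(f)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $P(M)$ for assertion (1), which does not involve $\ell$. Keep $M,\ell,m$ as above. Let $\cZ_1\subseteq\cZ\subseteq H^1(\Q_\ell,\bH)$ be generated by $\mathbf z_1$ and by all the $\mathbf z_D$ respectively, under $\Lambda$, $W_M$ and the Hecke operators. A superscript $\pm$ will denote an eigenspace of $W_M$.

The group $G_{\Q_\ell}$ is topologically finitely generated, so the cocycles with values in $\bH^\pm$ form a submodule of some $(\bH^\pm)^r$. In particular $\cZ$ is finitely generated over $\Lambda$. For any submodule $C$ of $(\bH^\pm)^r$, Lemma \ref{rank} applied to $(\bH^\pm)^r$ and to $(\bH^\pm)^r/C$ shows that the image of $C\otimes\sigma_k$ in $((\bH^\pm)^r\otimes\sigma_k)_G$ has dimension $\rk(C)k+O(1)$. Apply this to the coboundaries and to the cocycles representing $\cZ^\pm$ and $\cZ_1^\pm$. The Hecke operators separate the newforms, so Lemma \ref{kato} gives
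\begin{align}
\rk(\cZ^\pm)\,k&=\sum\nolimits_f\dim\langle z(f_D):D\in\mathcal D\rangle+O(1),\label{countZ}\\
\rk(\cZ_1^\pm)\,k&=\#\{f:z(f)\neq0\}+O(1).\label{countZ1}
\end{align}
Here $f$ runs over the newforms of level $M$ and weight $k$ with $W_M=\pm1$. There are $d^\pm k+O(1)$ of them, where $d^\pm=\frac12\rk\bH^\pm$, and their root number is $\pm(-1)^{k/2}$.

Let $k$ grow through the weights for which this root number is $-1$. By (K1) all the $z(f_D)$ then lie in one line, so \eqref{countZ} gives $\rk\cZ^\pm\leq d^\pm$. We claim that
\begin{equation}\label{equal}
\rk\cZ_1^\pm=\rk\cZ^\pm=d^\pm
\end{equation}
if $P(M)$ holds, and also if $(M,\ell)=(1,2)$. In the first case, apply \eqref{countZ1} and (K1) to the weights with root number $+1$. In the second case $d^+=1/12$ and $d^-=0$. The number of forms of level one with non-zero central value is unbounded in $k$ \cite{Luo}, so $\rk\cZ_1>0$. Lemma \ref{rank} then gives $\rk\cZ_1\geq1/12$, proving the claim.

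We next show that \eqref{equal} implies $P(M\ell^m)$. Let $f$ have level $M\ell^m$, weight $k\geq 8$, root number $+1$ and $L(f,k/2)=0$. There is $D\in\mathcal D$ with $L(f_D,k/2)\neq0$ \cite[Theorem B]{FH}. By Lemma \ref{kato} and (K1), $\exp^*\circ\pi_f$ induces a non-zero functional on $((\cZ/\cZ_1)\otimes\sigma_k)_{G_0(\ell^m)}$ with the Hecke eigenvalues of $f$. This space has bounded dimension, since $\cZ/\cZ_1$ has rank zero. So there are $O(1)$ such forms.

The case $(M,\ell,m)=(1,2,0)$ gives $P(1)$. Moreover $P(M)$ implies $P(M\ell^m)$ for all $\ell\nmid M$ and all $m$. Hence $P(M)$ holds for every $M$. Therefore \eqref{equal} always holds, and (2) follows from \eqref{countZ1}.
\end{proof}

\section{Anticyclotomic Iwasawa theory for Coleman families}

\subsection{Families of positive slope}\label{families}
We work over a finite extension $E$ of $\Q_p$, enlarged when necessary, and components are taken geometrically connected. Write $z$ for the identity character of $\Z_p^\times$ or of $\Q_p^\times$. A form of weight $k$ and nebentypus $\psi$ at $p$ has weight character $z^{k-2}\psi$. A Coleman family $\X$ comes with a character $\theta:\Z_p^\times\to\mathcal O(\X)^\times$ whose square is the weight character, and with the $U_p$-eigenvalue $a_p$, which has positive valuation everywhere. At a crystalline point, $\theta_x=z^{k/2-1}$.

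By \cite[Theorem 5.1.2]{CM}, $\X$ carries a locally free Galois representation of rank two. Let $V$ be its twist by $\theta^{-1}\circ\cyc$, so that $\det V=\cyc$. The fibre $V_x$ is absolutely irreducible for almost all $x$. We use two results on the geometry of $\X$. Put $T=\theta(1+p)-1$, and let $v$ be the $p$-adic valuation.
\begin{itemize}
\item[(G1)] For some $\nu>0$, the locus $v(T)<\nu$ in the eigencurve is a disjoint union of pieces which are finite and flat over annuli in weight space. On the $i$-th piece $v(a_p)=\alpha_i v(T)$, where the constants $\alpha_i$ tend to infinity.
\item[(G2)] $\X$ has infinite degree over weight space. That is, $(\theta,a_p^{-1})$ maps $\X$ onto the zero locus of an irreducible Fredholm series which is not a polynomial.
\end{itemize}
Statement (G1) is the halo theorem. It is proved in \cite{LWX} for definite quaternion algebras, which suffices whenever a prime divides $N$ exactly once, and in \cite{DY} in general. For (G2), a component of finite degree is finite over weight space \cite[Theorem 1.1]{HN}. The norm of $a_p$ is then a unit on an open disc, so it has constant valuation, and (G1) forces the component to be ordinary.

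\begin{lemma}\label{many}
For every $d$ there is an affinoid of $\X$ which, for infinitely many $k$, contains crystalline points attached to at least $d$ distinct newforms of weight $k$.
\end{lemma}

\begin{proof}
A non-zero function on a component of weight space vanishes at only finitely many integer weights. So the series in (G2) has at least $2d$ zeros at some integer weight. Over a small disc around this weight, its zero locus contains a reduced affinoid which is finite flat of degree at least $2d$. All but finitely many of its fibres have at least $2d$ points. Their slopes are bounded, so in large integer weight they are crystalline \cite{Col1}. Each newform accounts for at most two of them.
\end{proof}

We recall the behaviour of $V$ at a prime $\ell\neq p$ (see \cite[\S7.8]{BC}). The semisimplified action of inertia is constant on $\X$, and there are two cases.
\begin{itemize}
\item[(a)] For some $x$, the representation $V_x|_{G_{\Q_\ell}}$ is absolutely irreducible or has non-zero monodromy. Then this holds for almost all $x$. As the determinant is fixed, the semisimplification of $V_x|_{G_{\Q_\ell}}$ is constant on $\X$. It determines the local component, supercuspidal or special, of every $f_x$.
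\item[(b)] Otherwise inertia acts through $\mu\oplus\mu^{-1}$ for a fixed character $\mu$ of $\Z_\ell^\times$. Every $f_x$ is a principal series at $\ell$, with local root number $\mu(-1)$.
\end{itemize}
In both cases the local root numbers $\varepsilon_\ell(\X\otimes\eta)$ of $f_x\otimes\eta$ do not depend on $x$. Thus, for $\eta$ unramified at $p$ with $\eta^2=1$,
\begin{equation}\label{sign}
w(\X\otimes\eta)=-\theta(-1)\prod_{\ell\neq p}\varepsilon_\ell(\X\otimes\eta).
\end{equation}

\subsection{Companion families}\label{companions}

\begin{definition}
Two points $x,y$ of Coleman families form a \emph{companion pair} if $V_x\simeq V_y$ and
\[\theta_x=z^n\xi,\qquad\theta_y=z^{-n-1}\xi,\qquad a_p(x)=p^{2n+1}a_p(y),\]
for an integer $n\geq0$ and a finite order character $\xi$ which is non-trivial on $1+p\Z_p$.
\end{definition}

\begin{proposition}\label{pairs}
For every Coleman family $\X$ there is a Coleman family $\X'$ with the following properties.
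\begin{enumerate}
\item Some affinoid of $\X'$ contains infinitely many points $y$ which belong to a companion pair $(x,y)$ with $x\in\X$.
\item $\X'$ has the same tame level as $\X$, and $w(\X'\otimes\eta)=-w(\X\otimes\eta)$ for every $\eta$ unramified at $p$ with $\eta^2=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a root of unity $\zeta\neq1$ of $p$-power order with $v(\zeta-1)<\nu$. By (G2), $\X$ meets infinitely many of the pieces in (G1), and its intersection with each of them surjects onto an annulus. For each such piece with $\alpha_i$ large, choose $n\geq0$ with
\[2n+1<\alpha_i\,v(\zeta-1)\leq2n+3.\]
Choose a point $x\in\X$ on this piece with $\theta_x=z^n\xi$ and $\xi(1+p)=\zeta$. It corresponds to an overconvergent eigenform of weight $k=2n+2$ and nebentypus $\xi^2$, whose slope lies in $(k-1,k+1]$.

On the cokernel of $(q\,d/dq)^{k-1}:M^\dagger_{2-k}\to M_k^\dagger$, all finite slopes are at most $k-1$ \cite{Col1,Col2}. So this eigenform is the image of an eigenform of weight $2-k$, whose slope lies in $(0,2]$. The Eisenstein components are ordinary, so the latter form, with the square root $z^{-n-1}\xi$, defines a point $y$ of a Coleman family of tame level dividing $N$. The representations $V_x$ and $V_y$ have the same trace.

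The points $y$ have infinitely many different weights. These weights lie in finitely many closed discs, and the slopes are at most $2$. Hence infinitely many of the $y$ lie in one affinoid of one family $\X'$. After discarding finitely many, $V_y$ is absolutely irreducible and so isomorphic to $V_x$. This proves (1).

Let $\ell\neq p$. If $\X$ is in case (a), the semisimplification of $V_y|_{G_{\Q_\ell}}$ is the same for all our points $y$. These are Zariski dense, so $\X'$ is in case (a) with the same local component. If $\X'$ is in case (a), then $V_y|_{G_{\Q_\ell}}$ is irreducible or has non-zero monodromy for one of our points, so $\X$ is in case (a) too. Otherwise both families are in case (b), with the same $\mu$. So the conductors and the local root numbers agree. As $\theta_y(-1)=-\theta_x(-1)$, formula \eqref{sign} gives (2).
\end{proof}

The points $x$ above form a discrete set, so a statement about almost all points of $\X$ tells us nothing about them. But by (1), any property of almost all points of $\X'$ holds at some $y$.

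\subsection{Selmer groups and heights}\label{selmer}
Let $\R$ denote the Robba ring, $t\in\R$ Fontaine's element, and $\R(\delta)$ the $(\varphi,\Gamma)$-module of rank one attached to a character $\delta$ of $\Q_p^\times$. Define $\delta$ on $\X$ by $\delta|_{\Z_p^\times}=\theta^{-1}$ and $\delta(p)=a_p^{-1}$. By \cite[\S\S6.3--6.4]{KPX}, locally on $\X$ there is a morphism
\[\lambda:\mathbf D_{\mathrm{rig}}(V)\longrightarrow\R(\delta),\]
unique up to a unit, which is non-zero on every fibre. It is surjective at almost all points, including the crystalline ones. Its kernel is the local condition at $p$ which defines $\Sel$, and at crystalline points this condition is the Bloch--Kato one \cite{Pot}. Global Galois cohomology and $(\varphi,\Gamma)$-cohomology over $\X$ are computed by perfect complexes compatible with base change \cite{Pot,KPX}.

Let $F$ and $\Sigma$ be as in Theorem \ref{main2}, and let $S$ consist of the primes dividing $Np$ or ramified in $F$. Put $W=\Ind_F^\Q E=\bigoplus\eta$. Then $\lambda$ induces a map
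\[\partial=\bigoplus\partial_\eta:H^1(G_{\Q,S},V_x\otimes W)\longrightarrow H^1(\R(\delta_x)\otimes W).\]
Call $x$ \emph{regular} if the groups $H^0$ and $H^2$ vanish on both sides. Over the regular locus, the source and the target are vector bundles whose formation commutes with specialisation. Their $\eta$-parts are line bundles, by the Euler characteristic formulas.

At a regular point, Poitou--Tate duality and self-duality show that the local cohomology of $V_x\otimes W$ vanishes at each $\ell\in S$ other than $p$. So if $\lambda_x$ is also surjective, the Selmer complex of $V_x$ over $F$ is represented by $\partial$, placed in degrees $1$ and $2$.

\begin{proposition}\label{generic}
Almost all points of $\X$ are regular. The map $\partial_\eta$ vanishes on the regular locus if $\eta\in\Sigma$, and is non-zero at almost all points if $\eta\notin\Sigma$. Moreover there is a crystalline point $x$ with $L(f_x\otimes\eta,k/2)\neq0$ for all $\eta\notin\Sigma$.
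\end{proposition}

\begin{proof}
The twists $f_x\otimes\eta$ have bounded level prime to $p$. By Lemma \ref{many}, some affinoid contains infinitely many crystalline points at which all these twists satisfy both conditions of Proposition \ref{bounded}, with $\ell=p$. These points are regular. Indeed, the global $H^2$ vanishes by (K2), and the local groups vanish because $\pm a_p(x)$ is not an integral power of $p$, its complex absolute value being $p^{(k-1)/2}$. At such a point the source of $\partial_\eta$ is spanned by the zeta element of $f_x\otimes\eta$. By (K1), $\partial_\eta$ vanishes there exactly when $\eta\in\Sigma$. The proposition follows since these points are Zariski dense.
\end{proof}

For $\rho:G_F\to\Q_p$, put $W_\rho=\Ind_F^\Q(1+\epsilon\rho)$, a deformation of $W$ over $E[\epsilon]$, where $\epsilon^2=0$. The height $h_\rho$ is the Bockstein map $\Sel\to\tilde H^2_f$ of this deformation, followed by the duality isomorphism $\tilde H^2_f\simeq(\Sel)^*$; see \cite[Chapter 11]{Nek} and \cite{Ben}.

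Near a regular point, choose bases of the $\eta$-parts of the source and target of $\partial$, and lift them to the cohomology with $W_\rho$ in place of $W$. The map induced by $\lambda$ then has a matrix
\begin{equation}\label{matrix}
\partial_\rho=P+\epsilon R,
\end{equation}
with analytic entries and $P=\mathrm{diag}(\partial_\eta)$. By Proposition \ref{generic}, at almost all points the kernel and cokernel of $P$ are the $\Sigma$-parts. There the Bockstein map is the $\Sigma\times\Sigma$ block $R_\Sigma$ of $R$. The following local lemma will compute this block at a companion pair.

\begin{lemma}\label{sen}
Let $x$ belong to a companion pair $(x,y)$, and put $M=\R(\delta_x)$ and $M'=t^{2n+1}M$. The map $H^1(M'\otimes W_\rho)\to H^1(M\otimes W_\rho)$ is $\epsilon$ times a map
\[A:H^1(M'\otimes W)\longrightarrow H^1(M\otimes W).\]
Both spaces can be identified with $F\otimes E$, compatibly with $\Gal(F/\Q)$, so that $A$ is multiplication by $a_\rho$.
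\end{lemma}

\begin{proof}
Since $\xi$ is ramified, $M\otimes W_\rho$ and $M'\otimes W_\rho$ have cohomology only in degree one, free of rank $[F:\Q]$ over $E[\epsilon]$. So our map, placed in degrees $0$ and $1$, computes the cohomology of $(M/M')\otimes W_\rho$. In terms of $B$-pairs \cite[\S2]{Nak1}, this is the Galois cohomology of
\[\bigl(t^{-n}B_{\mathrm{dR}}^+/t^{n+1}B_{\mathrm{dR}}^+\bigr)\otimes W_\rho,\]
because $M$ is de Rham of rank one with the same weight as $\cyc^{-n}$. By Tate's theorem only the graded piece $\C_p$ contributes. By Shapiro's lemma we obtain
\[\prod_{\mathfrak p\mid p}R\Gamma\bigl(F_{\mathfrak p},\C_p\otimes E[\epsilon](1+\epsilon\rho)\bigr).\]
Modulo $\epsilon$, this complex has $H^0=F\otimes E$ and $H^1=(F\otimes E)\log\cyc$. Comparing dimensions, our map vanishes modulo $\epsilon$, and $A$ is the Bockstein map $H^0\to H^1$. This is the cup product with $\rho=a_\rho\log\cyc$.
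\end{proof}

\subsection{$p$-adic $L$-functions}\label{theta}
Suppose that $K$ satisfies the hypotheses of Theorem \ref{main1}. Let $B$ be the definite quaternion algebra of discriminant $N^-$. Fix an Eichler order $\mathcal O\subset B$ of level $N^+$ containing $\mathcal O_K$, and an isomorphism $\mathcal O_p\simeq\mathrm M_2(\Z_p)$ under which $K_p$ is diagonal. Put
\[Y=B^\times\backslash\widehat B^\times/\widehat\Q^\times\prod_{\ell\neq p}\mathcal O_\ell^\times.\]

Extend $\theta$ to $\Q_p^\times$ by $\theta(p)=1$, and let $\mathcal D_\theta$ be the space of locally analytic distributions on $\Z_p$. A matrix $g=\smat abcd\in\mathrm M_2(\Z_p)$ with $p\mid c$, $p\nmid d$ and $\det g\neq0$ acts on it by
\[\int h\,d(g\mu)=\int\theta\Bigl(\frac{(cz+d)^2}{\det g}\Bigr)\,h\Bigl(\frac{az+b}{cz+d}\Bigr)\,d\mu(z).\]
Let $S_\theta$ be the space of functions $\Phi:Y\to\mathcal D_\theta$ with $\Phi(ug)=g^{-1}\Phi(u)$ for $g$ in the Iwahori subgroup. It carries the Hecke operators away from $Np$ and the operator
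\[(U_p\Phi)(u)=\sum_{b=0}^{p-1}\smat pb01\Phi\bigl(u\smat pb01\bigr).\]
By the $p$-adic Jacquet--Langlands correspondence \cite{Che} and multiplicity one, locally on $\X$ there is a family of non-zero eigenforms $\Phi_x\in S_{\theta_x}$ with the eigenvalues of $x$. It is unique up to a unit, and for almost all $x$ the form $\Phi_x$ spans its eigenspace.

For $s$ near $0$, let $\chi_s$ be the character of the anticyclotomic $\Z_p$-extension which is near the trivial one and, as an idele class character, satisfies $\chi_s\smat z001=\langle z\rangle^s$ for $z\in\Z_p^\times$.

\begin{definition}
The \emph{theta element} of $\X$ is
\[\Theta(x,s)=\sum_{\mathfrak a}\chi_s(\mathfrak a)\int_{\Z_p^\times}\theta_x(z)\langle z\rangle^s\,d\Phi_x(\mathfrak a),\]
where $\mathfrak a\in\widehat K^\times$ runs over representatives of the class group of $K$.
\end{definition}

The summands do not depend on the representatives, and the Taylor coefficients of $\Theta$ in $s$ are sections of a line bundle on $\X$. At a crystalline point, $\Theta$ is the usual theta element built from Gross points of $p$-power conductor. The explicit Waldspurger formula \cite[Theorem A]{CH} gives
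\begin{equation}\label{gross}
\Theta(x,0)^2=c_x\Bigl(1-\frac{p^{k/2-1}}{a_p(x)}\Bigr)^4\frac{L(f_x/K,k/2)}{\Omega_x},
\end{equation}
for a period $\Omega_x$ and a constant $c_x\neq0$. The Euler factor is non-zero, since $a_p(x)$ has complex absolute value $p^{(k-1)/2}$.

\begin{lemma}\label{factor}
Let $(x,y)$ be a companion pair of tame level $N$, and suppose that $\Phi_y$ spans its eigenspace. Then, for some $c\neq0$,
\[\Theta(x,s)=c\prod_{j=-n}^{n}(s+j)\cdot\Theta(y,s).\]
\end{lemma}

\begin{proof}
Let $\iota:\mathcal D_{\theta_y}\to\mathcal D_{\theta_x}$ be the transpose of $(d/dz)^{2n+1}$. By Bol's identity it commutes with the Iwahori subgroup, and on forms it satisfies $U_p\iota=p^{2n+1}\iota U_p$. It is injective, and its cokernel is the dual of the locally polynomial functions of degree at most $2n$. Eigenforms of finite slope with values in this cokernel are classical of weight $2n+2$, so their slope is at most $2n+1$.

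The slope of $x$ is greater than $2n+1$. Hence $\Phi_x=\iota\Phi'$ for some $\Phi'\in S_{\theta_y}$. This form has the eigenvalues of $y$, so $\Phi'=c\,\Phi_y$. It remains to observe that on $\Z_p^\times$
\[\Bigl(\frac d{dz}\Bigr)^{2n+1}\bigl(\theta_x(z)\langle z\rangle^s\bigr)=\prod_{j=-n}^n(s+j)\cdot\theta_y(z)\langle z\rangle^s.\qedhere\]
\end{proof}

\section{Proofs of the main results}

In both proofs $\X'$ is the family given by Proposition \ref{pairs}.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\eta$ be the quadratic character of $K$. The hypothesis on $N^-$ says that $\eta(-N)=1$, so $w(\X\otimes\eta)=w$. Proposition \ref{generic} for $F=K$ gives $\dim\Sel(K,V_x)=1-w$ for almost all $x$.

Suppose that $w=+1$. The same proposition gives a crystalline point with $L(f_x/K,k/2)\neq0$. By \eqref{gross}, $\Theta(x,0)$ is a non-zero section of a line bundle on the smooth connected curve $\X$. So it is non-zero for almost all $x$.

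Suppose that $w=-1$. By \eqref{gross}, $\Theta(x,0)$ vanishes at all crystalline points, hence identically. The family $\X'$ has tame level $N$ and root number $+1$, so the previous case applies to it. By Proposition \ref{pairs}(1) there is a companion pair $(x_0,y_0)$ such that $\Theta(y_0,0)\neq0$ and $\Phi_{y_0}$ spans its eigenspace. Lemma \ref{factor} gives
\[\frac{\partial\Theta}{\partial s}(x_0,0)=c\,(-1)^n(n!)^2\,\Theta(y_0,0)\neq0.\]
So $\Theta(x,s)$ has a simple zero at $s=0$ for almost all $x$, and $L_p(x/K,s)$ has a double zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) The dimension is given by Proposition \ref{generic}. For $\eta\in\Sigma$ we have $w(\X'\otimes\eta)=+1$. So by Proposition \ref{generic} for $\X'$ and Proposition \ref{pairs}(1), there is a companion pair $(x_0,y_0)$ such that
\begin{itemize}
\item $y_0$ is regular and $\lambda_{y_0}$ is surjective;
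\item the map $\partial_\eta$ at $y_0$ is non-zero for every $\eta\in\Sigma$.
\end{itemize}
The point $x_0$ is regular as well, since $V_{x_0}\simeq V_{y_0}$ and $\xi$ is ramified.

We have $\delta_{y_0}=z^{2n+1}\delta_{x_0}$, so $\R(\delta_{y_0})=M'\subset M=\R(\delta_{x_0})$ in the notation of Lemma \ref{sen}. The kernel of $\lambda_{y_0}$ has rank one, with character $z^{-n}\xi$ on $\Z_p^\times$. It admits no non-zero morphism to $M$, because $\xi^2\neq1$. Therefore $\lambda_{x_0}$ is, up to a non-zero scalar, the composite of $\lambda_{y_0}$ with the inclusion $M'\subset M$.

Let $P'$ be the diagonal matrix of $\partial$ at $y_0$. By Lemma \ref{sen}, in suitably scaled bases the matrix \eqref{matrix} at $x_0$ is $\epsilon AP'$. Its $\Sigma\times\Sigma$ block gives
\[R_\Sigma(x_0)=A_\Sigma P'_\Sigma,\]
and $P'_\Sigma$ is invertible by the choice of $y_0$. The block $A_\Sigma$ is multiplication by $a_\rho$ on $F_\Sigma\otimes E$, followed by the projection to $F_\Sigma\otimes E$. The eigenspaces of $F$ are orthogonal for the trace form, so the rank of $A_\Sigma$ is that of the form $\Tr(a_\rho uv)$ on $F_\Sigma\otimes E$.

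The rank of $R_\Sigma$ near $x_0$ is at least its rank at $x_0$. On a punctured neighbourhood of $x_0$, the matrix $R_\Sigma$ represents $h_\rho$. Finally, the Bockstein map is a morphism of coherent sheaves on the smooth connected curve $\X$, so its rank is the same at almost all points. This proves (1).

(2) The map $\rho\mapsto a_\rho$ commutes with $\Gal(F/\Q)$. It is injective, because a homomorphism with $a_\rho=0$ is unramified everywhere. By class field theory the anticyclotomic homomorphisms form a space of dimension $[F:\Q]/2$. So their Sen weights fill the odd part of $F\otimes\Q_p$.

Choose a generator $e_\eta$ of each eigenspace of $F$, and write $a_\rho=\sum X_\psi e_\psi$, where $\psi$ runs over the odd characters. The entry $\Tr(a_\rho e_\eta e_{\eta'})$ is zero if $\eta$ and $\eta'$ have the same parity, and is a non-zero rational multiple of $X_{\eta\eta'}$ otherwise.

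We claim that every square submatrix with rows indexed by even characters and columns by odd characters has non-zero determinant, as a polynomial in the $X_\psi$. Choose a variable which occurs in it. This variable occurs at most once in each row and in each column. If it occurs $j$ times, the coefficient of its $j$-th power is a non-zero multiple of the minor obtained by deleting those $j$ rows and columns. The claim follows by induction on the size.

Thus the form $\Tr(a_\rho uv)$ on $F_\Sigma\otimes\Q_p$ has rank $2\min(r^+,r^-)$ for $\rho$ in a non-empty Zariski open set. By (1), this is a lower bound for the rank of $h_\rho$ at almost all $x$. It is also an upper bound, since the two eigenspaces of complex conjugation are isotropic.
\end{proof}

\end{document}
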